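\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Imm}{\operatorname{Imm}}
\newcommand{\Ebar}{\overline{\Emb}}
\newcommand{\map}{\operatorname{Map}}
\newcommand{\nat}{\operatorname{Nat}}
\newcommand{\hnat}{\operatorname{hNat}}
\newcommand{\tnat}{\widetilde{\hnat}}
\newcommand{\Sect}{\operatorname{Sect}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Fin}{\operatorname{Fin}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\iso}{\operatorname{Iso}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\TP}{\operatorname{P}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\dg}{\mathrm{deg}}
\newcommand{\dis}{\mathrm{dis}}
\DeclareMathOperator*{\holim}{holim}
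\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bC}{\mathbf{C}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Derivatives of embedding functors]{Derivatives of Embedding Functors: Arbitrary Targets and the Unstable Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ebar(M,N)$ be the space of embeddings modulo immersions. We determine all the derivatives, in the sense of orthogonal calculus, of the space-valued functor $V\mapsto\Ebar(M,N\times V)$. The $n$-th derivative is the twisted cohomology of a space of connected graphs with legs marked by points of $M$, with coefficients in Thom spectra over spaces of maps from graphs to $N$. The result is integral, and needs no parallelizability, connectivity or tameness assumption. For tame $M$ we also determine the Taylor polynomials and the layers of $\Sigma^\infty\Ebar(M,N\times V)$ for every $N$. This proves a formula that Arone established for tame stably parallelizable $N$ and conjectured in general. Finally, we show that the unstable tower converges in handle codimension at least three, with an explicit rate. Boundary conditions are allowed throughout.
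\end{abstract}

\maketitle

\section{Introduction}

Let $h\colon M\hookrightarrow N$ be an embedding of smooth manifolds, and let $d=\dim N$. Write $\Ebar(M,N)$ for the homotopy fiber over $h$ of $\Emb(M,N)\to\Imm(M,N)$. This paper is about the Taylor tower, in Weiss's orthogonal calculus \cite{W95}, of the functor of Euclidean spaces
$$V\mapsto F(M,V):=\Ebar(M,N\times V).$$
Arone \cite[Theorem 1.3]{Ar} expressed the layers of $\Sigma^\infty F$ in terms of forests marked in $M$, assuming that $M$ and $N$ are tame and that $N$ is stably parallelizable. His paper leaves two problems. The first is his conjecture that parallelizability can be dropped if a sphere in the formula is replaced with a Thom space \cite[Remark 1.4]{Ar}. The second is to find the derivatives of $F$ itself. He announced that a sequel would describe them using connected graphs \cite[Remark 1.6]{Ar}, so the idea that the answer should take this form is his. As far as we know the sequel has not appeared, and Malin and Taggart \cite[Introduction]{MT} mention the computation of the unstable derivatives as an outstanding application of a conjectural chain rule. We solve both problems.

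We allow $M$ and $N$ to have boundary, with $\partial M$ compact, so that long knots are included. All immersions are neat and agree with $h$ on $\partial M$. They carry the weak $C^\infty$ topology, and $\Emb$ is the subspace of injective ones. We call $M$ \emph{tame} if it is obtained from a compact manifold by deleting some boundary components. The setting of \cite{Ar} is $\partial M=\partial N=\emptyset$.

For a functor $X$ of Euclidean spaces, $\TP_nX$, $\D_nX$ and $\partial_nX$ denote the $n$-th Taylor polynomial, layer and derivative. Thus $\partial_nX$ is a spectrum with an action of $\OO(n)$, and $\D_nX(V)$ is $(\partial_nX\wedge S^{nV})_{h\OO(n)}$, or $\Omega^\infty$ of this spectrum if $X$ is space-valued. We write $\partial_nF(M)$ for the derivative of $F(M,-)$. To state the results we need two indexing categories and a coefficient system. Fix $n\ge1$.

The first category is taken from \cite{Ar}. A \emph{partition} $\Lambda$ is an equivalence relation on a finite set $s(\Lambda)$. Its \emph{excess} is the number of elements minus the number of blocks. The objects of $\calE_n$ are the partitions of excess $n$ without singleton blocks. A morphism $\Lambda\to\Lambda'$ is a map of sets under which the image of $\Lambda$ generates $\Lambda'$. Let $\calP(\Lambda)$ be the poset of refinements of $\Lambda$. Let $T_\Lambda$ be the quotient of $|\calP(\Lambda)|$ by the simplices that omit $\Lambda$ or omit the discrete partition. This is a covariant functor on $\calE_n$. Put $M^\Lambda=M^{s(\Lambda)}$. Let $\Delta^\Lambda M$ consist of those $\alpha\in M^\Lambda$ for which the partition of $\alpha(s(\Lambda))$ generated by $\Lambda$ has excess less than $n$. For any finite set $s$, let $\partial(M^s)$ be the set of points with some coordinate in $\partial M$.

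The second category consists of graphs. A \emph{hairy graph} $\Gamma$ is a finite graph, possibly with loops and multiple edges, in which every vertex is either univalent (a \emph{leg}) or at least trivalent (\emph{internal}), and every component has a leg. Let $s(\Gamma)$ and $E(\Gamma)$ be its sets of legs and edges. Identifying all the legs gives a based graph $\hat\Gamma$, from which $\Gamma$ can be recovered. The \emph{rank} of $\Gamma$ is the first Betti number of $\hat\Gamma$. The objects of $\calG_n$ are the hairy graphs of rank $n$. A morphism $\Gamma\to\Gamma'$ is the collapse of a forest in $\hat\Gamma$, followed by a based isomorphism with $\hat\Gamma'$. This category has finitely many isomorphism classes, and is familiar from the study of automorphisms of free groups \cite{HV}.

Given such a morphism, each leg of $\Gamma'$ comes from a half-edge of $\Gamma$. The vertex of this half-edge is joined to a unique leg of $\Gamma$ by a possibly empty path of collapsed edges. This gives a map $s(\Gamma')\to s(\Gamma)$, and makes $M^\Gamma:=M^{s(\Gamma)}$ a covariant functor on $\calG_n$. A disconnected hairy graph maps only to disconnected ones, so there is a subfunctor
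$$\delta M^\Gamma=\begin{cases}\partial(M^\Gamma)&\text{if $\Gamma$ is connected,}\\ M^\Gamma&\text{otherwise.}\end{cases}$$
The role of $T_\Lambda$ is played by a space of edge lengths. Let $W_\Gamma$ be the quotient of $[0,1]^{E(\Gamma)}$ by the subspace where some edge has length $1$ or the edges of length $0$ contain a cycle of $\hat\Gamma$. Giving collapsed edges length $0$ makes $W_\Gamma$ a contravariant functor.

Now for the coefficients. Given $\alpha\in M^\Gamma$, consider the space of maps $f\colon\Gamma\to N$ that equal $h\alpha$ on the legs. A connection makes $f^*TN$ a local system on $\Gamma$. The groups $H^1(\Gamma,s(\Gamma);f^*TN)$ then form a vector bundle of rank $nd$ over this space. Let $\Theta$ be its Thom spectrum. For a partition $\Lambda$, do the same with the disjoint union of the cones on the blocks in place of $\Gamma$. Definition~\ref{D:Theta} gives the strictly functorial model that we will use. Writing $H=H^1(\Gamma,s(\Gamma);\R)$, put
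$$\Theta_V=\Theta\wedge S^{H\otimes V},\qquad \theta=\Theta\wedge\iso(\R^n,H)_+.$$
The group $\OO(n)$ acts on $\theta$ through the space of linear isomorphisms.

Finally, let $(Y,Y_0)$ be a covariant functor from a category $\calC$ to pairs of spaces. Let $\Psi$ be a spectrum-valued functor on the Grothendieck construction $\calC\ltimes Y$. As in \cite{Ar}, we set
$$\tnat_\calC\big((Y,Y_0);\Psi\big)=\operatorname{hofiber}\Big(\holim_{\calC\ltimes Y}\Psi\longrightarrow\holim_{\calC\ltimes Y_0}\Psi\Big).$$
We define two spectra with an action of $\OO(n)$:
\begin{align*}
\bG_n(M)&=\tnat_{\calG_n}\big((M^\Gamma,\partial(M^\Gamma));\map_*(W_\Gamma,\theta)\big),\\
\bC_n(M)&=\tnat_{\calG_n}\big((M^\Gamma,\delta M^\Gamma);\map_*(W_\Gamma,\theta)\big).
\end{align*}
One may think of $\bG_n(M)$ as the twisted cohomology of the moduli space of metric graphs with legs marked in $M$, with compact supports in the direction of the edge lengths. The spectrum $\bC_n(M)$ is the same thing for the open subspace of connected graphs.

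Here are our main results. In both, $N$ is arbitrary.

\begin{theorem}\label{T:Stable}
Let $M$ be tame. There are equivalences
\begin{enumerate}
\item $\D_n\Sigma^\infty F(M,V)\simeq\tnat_{\calE_n^{\op}}\big((M^\Lambda,\Delta^\Lambda M\cup\partial(M^\Lambda));\map_*(T_\Lambda,\Theta_V)\big)$, natural in $V$;
\item $\partial_n\Sigma^\infty F(M)\simeq\bG_n(M)$, as spectra with an action of $\OO(n)$.
\end{enumerate}
Both are natural with respect to tame open subsets of $M$ containing $\partial M$.
\end{theorem}

\begin{theorem}\label{T:Unstable}
For every $M$, tame or not, there is an equivalence of spectra with an action of $\OO(n)$
$$\partial_nF(M)\simeq\bC_n(M).$$
If $M$ is tame, the Hurewicz map $\partial_nF(M)\to\partial_n\Sigma^\infty F(M)$ corresponds to the canonical map $\bC_n(M)\to\bG_n(M)$.
\end{theorem}

\begin{remark}
When $\partial M=\emptyset$, Theorem~\ref{T:Stable}(1) is the formula conjectured by Arone. He uses strict limits, which in this case agree with homotopy limits \cite[Section 3 and Lemma 8.1]{Ar}. The obstacle he points out is the lack of a model for the Taylor polynomials for general $N$. Corollary~\ref{C:Polynomials} supplies one. The remaining hypothesis, that $M$ is tame, cannot be removed from Theorem~\ref{T:Stable}; see Example~\ref{Ex:Wild}.
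\end{remark}

Filtering by the number of edges breaks the layers into explicit pieces. We write $\Sect((Y,Y_0);A)$ for the spectrum of sections of a bundle of spectra $A$ over $Y$ that are trivial over $Y_0$.

\begin{proposition}\label{P:Filtration}
The spectrum $(\bC_n(M)\wedge S^{nV})_{h\OO(n)}$ has a finite filtration with quotients
$$\map_*\Big(S^{E(\Gamma)},\Sect\big((M^\Gamma,\partial(M^\Gamma));\Theta_V\big)\Big)_{h\Aut(\Gamma)},$$
one for each isomorphism class of connected hairy graphs $\Gamma$ of rank $n$.
\end{proposition}

\begin{remark}
Take $N$ to be a Euclidean space or a disc, and $M$ tame. The rational homotopy groups of these quotients are spanned by connected graphs with legs decorated by $H^*(M,\partial M;\mathbb Q)$. Such graphs generate the hairy graph complexes with which Arone and Turchin \cite{AT} and Fresse, Turchin and Willwacher \cite{FTW} compute the rational homotopy of spaces of embeddings into Euclidean space. Those are the closest earlier results to Theorem~\ref{T:Unstable} that we know. They rest on formality of the little discs operad, which we do not use.
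\end{remark}

The layers do assemble to the space of interest, in the whole range in which the Goodwillie--Klein--Weiss theorem applies.

\begin{theorem}\label{T:Convergence}
Suppose that $M$ is tame and is built from a collar of $\partial M$ with handles of index at most $p$, where $1\le p\le d-3$. Then the map
$$\Ebar(M,N)\longrightarrow\TP_nF(M,\R^0)$$
is $\big((n+1)(d-p-2)-p+1\big)$-connected.
\end{theorem}

The formulas also give tangential homotopy invariance, of the kind anticipated in \cite[Remark 1.14]{Ar}. For the related invariance results about configuration spaces of closed manifolds, see \cite{Id} and the references there.

\begin{corollary}\label{C:Invariance}
Let $h'\colon M'\hookrightarrow N'$ be another embedding, with $\dim N'=d$. Suppose there are homotopy equivalences $f\colon(M,\partial M)\to(M',\partial M')$ and $g\colon N\to N'$ such that $gh\simeq h'f$ and $g^*TN'$ is stably isomorphic to $TN$. Then $\Ebar(M,N\times-)$ and $\Ebar(M',N'\times-)$ have equivalent derivatives. If $M$ and $M'$ are tame, so do their suspension spectra.
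\end{corollary}

Let us describe the proof. As in \cite{Ar}, embedding calculus reduces the problem to a union $U$ of balls in $M$. The difficulty is to keep track of inclusions that put several balls into one. Arone does this with embeddings that are translations on each ball, which is why he needs $N$ to be open in a Euclidean space. We use instead all immersions that are injective on each ball, and record only which pairs of balls have disjoint images. This gives a finite cube that is strictly functorial in $U$, for every $N$.

The same cube is available for the cartesian powers of $F(U,V)$, and it is compatible with the diagonal maps between them. We rewrite the resulting formula in terms of all hairy graphs, by showing that the additional graphs cancel in pairs. In that form the dependence on the cartesian power is transparent: each component of a graph is assigned to one factor. The unstable derivative turns out to be the primitive part of the stable derivatives of the powers, and this selects the connected graphs.

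{\bf Section by section outline}: Section~\ref{S:Prelim} collects what we need from calculus of functors and about homotopy limits. Section~\ref{S:Partitions} constructs $\Theta$ and proves two facts about the spaces $T_\Lambda$. In Section~\ref{S:Balls} we find the stable Taylor tower for a union of balls. Section~\ref{S:Graphs} passes from partitions to graphs, and Section~\ref{S:Unstable} from stable to unstable derivatives. The proofs are completed in Section~\ref{S:End}.

\section{Preliminaries}\label{S:Prelim}

We work in the $\infty$-categories of spaces and spectra. A bundle of spectra is a local system, and $\calC\ltimes Y\to\calC$ is the left fibration classified by $Y$. The comparison maps in Sections~\ref{S:Partitions}--\ref{S:Graphs} are given by strictly natural point-set formulas, applied levelwise in the case of spectra. When we use singular complexes, we regard the category of Euclidean spaces as simplicially enriched.

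\subsection{Orthogonal calculus}
Say that a map of functors has \emph{order $a$} if, for some constant $c$, it is $(a\dim V-c)$-connected whenever $\dim V$ is large. We use the following standard facts from \cite{W95} and its erratum; see also \cite{BO}.
\begin{enumerate}
\item[(O1)] $\TP_n$, $\D_n$ and $\partial_n$ preserve finite homotopy limits. On spectrum-valued functors they preserve homotopy colimits, and $\partial_n\Omega^\infty X\simeq\partial_nX$.
\item[(O2)] A map of order $n+1$ induces an equivalence on $\TP_n$.
\item[(O3)] A homotopy limit of $n$-polynomial functors is $n$-polynomial, and $\partial_n$ preserves such limits. Indeed, for $n$-polynomial $X$ the iterated homotopy fibers $X^{(n)}(V)$ that define the derivative already form an $\Omega$-spectrum.
\item[(O4)] If $\TP_0X\simeq*$, then $\TP_nX$ is the homotopy fiber of a map from $\TP_{n-1}X$ to the canonical delooping of $\D_nX$.
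\end{enumerate}
For $n\ge1$, the functors $\Sigma^\infty X$ and $\Sigma^\infty_+X$ have naturally equivalent $n$-th layers.

\subsection{Embedding calculus}
Let $\calO(M)$ be the poset of open subsets of $M$ of the form $U=U_*\sqcup\coprod_{i\in S}U_i$. Here $U_*$ is an open collar of $\partial M$, the set $S$ is finite, and each $U_i$ is an open ball. Let $\calO_k(M)$ be the subposet where $|S|\le k$.

\begin{lemma}\label{L:Descent}
Let $M$ be tame, and let $X$ be $F$, $\Sigma^\infty F$ or $\Sigma^\infty_+F$. Then
$$\TP_nX(M,V)\longrightarrow\holim_{U\in\calO(M)}\TP_nX(U,V)$$
is an equivalence. The same holds for $\D_n$ and $\partial_n$.
\end{lemma}

\begin{proof}
This is a standard consequence of the disjunction estimates; compare \cite{W04}. Let $M'\subset M$ be a compact codimension zero submanifold that is a neighborhood of $\partial M$. Let $A_1,\dots,A_r$ be disjoint handles attached to $M'$, of indices $q_i$. For $T\subset\{1,\dots,r\}$, let $M_T$ be the interior in $M$ of $M'\cup\bigcup_{i\in T}A_i$. We call this a handle $r$-cube.

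Put $e=d+\dim V$. For $r\ge2$ and $e$ large, the cube $\Emb(M_T,N\times V)$ is $(3-e+\sum_i(e-q_i-2))$-cartesian, by Goodwillie and Klein \cite{GK}; see \cite[Section 1]{GW}. The corresponding cube of immersion spaces is cartesian. By general position, each $F(M_T,V)$ is $(e-2\dim M-2)$-connected. Hence, for a constant $c$, every $j$-dimensional face of $F(M_T,V)$ with $j\ge1$ is $(\frac j2\dim V-c)$-cartesian. By the dual Blakers--Massey theorem \cite[Theorem 2.6]{G2}, the whole cube is $(\frac r2\dim V-c')$-cocartesian. By (O1) and (O2), $\TP_nX$ therefore takes handle $r$-cubes to cartesian cubes for $r\ge2n+2$. It also takes isotopy equivalences to equivalences.

For $k\ge2n+1$, the functor $M''\mapsto\holim_{U\in\calO_k(M'')}\TP_nX(U,V)$ is an isotopy functor that is polynomial of degree at most $k$, and it agrees with $\TP_nX$ on $\calO_k(M)$ \cite[Sections 3, 4 and 10]{W99}. The induction on handles in the proof of \cite[Theorem 5.1]{W99} shows that the two agree on tame $M$. That part of the proof uses only the properties just checked. Now take the limit over $k$. The last assertion follows by taking fibers and by (O3).
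\end{proof}

\subsection{Twisted natural transformations}
The spectrum $\tnat$ can be computed over the twisted arrow category \cite[Section 3]{Ar}:
\begin{equation}\label{E:Twisted}
\tnat_\calC\big((Y,Y_0);\Psi\big)\simeq\holim_{c\to c'}\Sect\big((Y(c),Y_0(c));\Psi(c',-)\big),
\end{equation}
where $\Psi(c',-)$ is pulled back along $Y(c)\to Y(c')$. So it satisfies excision, and it takes homotopy colimits of pairs over $Y$ to homotopy limits.

\begin{lemma}\label{L:Cosheaf}
Each of $\bG_n(M)$, $\bC_n(M)$ and the right side of Theorem~\ref{T:Stable}(1) is the homotopy limit of its values on $U\in\calO(M)$. Each takes increasing unions of open sets to homotopy limits.
\end{lemma}

\begin{proof}
The poset of those $U$ that contain a given finite subset of $M$ is cofiltered, hence contractible. By \cite[Theorem A.3.1]{Lu}, every subspace $Y\subset M^s$ is then the homotopy colimit of its open subsets $Y\cap U^s$. The same is true for an increasing union. Apply \eqref{E:Twisted}.
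\end{proof}

\begin{lemma}\label{L:Representable}
Suppose that a spectrum-valued functor $A$ on $\calC\ltimes Y$ takes all morphisms to equivalences. For a contravariant functor $w$ from $\calC$ to pointed spaces, put $\Phi(w)=\tnat_\calC((Y,Y_0);\map_*(w,A))$. Then $\Phi$ takes homotopy colimits to homotopy limits, and evaluation at the identity of $c$ is an equivalence
$$\Phi(\calC(-,c)_+)\simeq\Sect\big((Y(c),Y_0(c));A\big).$$
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, the left side is $\tnat_{\calC\downarrow c}((Y,Y_0);A)$. Since $A$ inverts all morphisms, this is the spectrum of sections over the pair $\hocolim_{\calC\downarrow c}(Y,Y_0)$. That pair is equivalent to $(Y(c),Y_0(c))$, because $\calC\downarrow c$ has a final object.
\end{proof}

\section{Partitions and free groupoids}\label{S:Partitions}

\subsection{The coefficient bundle}
Consider groupoids $\Pi$ with a finite set of objects $s(\Pi)$ that are freely generated by $n$ arrows. We call such a set of arrows a \emph{basis}. A functor $f\colon\Pi\to\Pi'$ is \emph{strict} if it carries a basis bijectively onto a basis. Equivalently, for every groupoid $\mathbb A$ and every map $y$ from $s(\Pi')$ to its objects, functors $\Pi'\to\mathbb A$ extending $y$ correspond bijectively to functors $\Pi\to\mathbb A$ extending $yf$. So the condition does not depend on the basis.

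A partition of excess $n$ is such a groupoid, and its bases are its oriented spanning forests. The morphisms of $\calE_n$ are strict functors. A hairy graph $\Gamma$ of rank $n$ also gives such a groupoid $\Pi_\Gamma$, the fundamental groupoid on the set of legs. Given $\Gamma\to\Gamma'$, contract the collapsed edges in $\Gamma$ itself. This is a homotopy equivalence, and the result is $\Gamma'$ with its legs identified along $s(\Gamma')\to s(\Gamma)$. We obtain a strict functor $\Pi_{\Gamma'}\to\Pi_\Gamma$, compatibly with composition.

By a \emph{path groupoid} for $N$ we mean a topological groupoid $\PP$ with object space $N$, acting linearly on $TN$, such that $\PP\to N\times N$ is a fiber bundle and the unit $N\to\PP$ is a weak equivalence. Path groupoids exist. We may assume that $N$ is connected. By Milnor \cite[Sections 3 and 5]{Mi}, there is a principal bundle $E\to N$ with contractible total space, with group $G$ say, such that every principal bundle over $N$ is induced from it by a continuous homomorphism. Thus $TN\cong E\times_G\R^d$, and we can take $\PP=(E\times E)/G$. Fix any path groupoid.

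\begin{definition}\label{D:Theta}
For $y\in N^{s(\Pi)}$, let $\Omega^\Pi_yN$ be the space of functors $\rho\colon\Pi\to\PP$ that equal $y$ on objects. A \emph{cocycle} for $\rho$ assigns to each arrow $p\colon a\to b$ a vector $z(p)\in T_{y_a}N$, so that
$$z(qp)=z(p)+\rho(p)^{-1}z(q).$$
Cocycles may be prescribed freely on a basis, so they form a vector bundle $\xi$ of rank $nd$ over $\Omega^\Pi_yN$. Let $\Theta(\Pi,y)$ be its Thom spectrum. Define $\Theta_V$ and $\theta$ as in the introduction, with $H=\operatorname{Hom}(\Pi,\R)$.
\end{definition}

These are bundles of spectra over $N^{s(\Pi)}$. A strict functor $f\colon\Pi\to\Pi'$ induces an isomorphism $\Theta(\Pi',y)\to\Theta(\Pi,yf)$. Taking $y=h\alpha$, we get functors on $\calE_n^{\op}\ltimes M^\Lambda$ and $\calG_n\ltimes M^\Gamma$ that invert all morphisms. Since $\iso(\R^n,H)/\OO(n)$ is contractible, $(\theta\wedge S^{nV})_{h\OO(n)}\simeq\Theta_V$ naturally. So $\Theta_V$ is homogeneous of degree $n$, with derivative $\theta$.

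Put $L=\operatorname{int}(N)\times V$. Let $\Lambda$ be a partition of $s$, and let $y\in N^s$. Let $B_y$ be the weakly contractible space of tuples $(\gamma_a)_{a\in s}$ of paths in $N\times V$, where $\gamma_a$ starts at $(y_a,0)$ and ends in $L$. The endpoints define a fibration $B_y\to L^s$. Let $L_\Lambda\subset L^s$ be the submanifold of maps that are constant on each block. Let $B_y^\Lambda\subset B_y$ be the preimage of its complement, and let $C(\Lambda,y)$ be the mapping cone of $B^\Lambda_y\to B_y$. The next lemma is essentially in \cite[Section 5]{Ar}; we need to check its naturality in our model.

\begin{lemma}\label{L:Thom}
There is an equivalence $\Sigma^\infty C(\Lambda,y)\simeq\Theta_V(\Lambda,y)$, natural in $y$, in $V$, and with respect to strict functors between partitions.
\end{lemma}

\begin{proof}
Let $\nu$ be the normal bundle of $L_\Lambda$. Let $S\nu$ be its bundle of rays, and let $\mathrm{Bl}$ be the spherical blowup of $L^s$ along $L_\Lambda$. Then $L^s$ is the homotopy pushout of $L_\Lambda\leftarrow S\nu\to\mathrm{Bl}$. Pulling back the fibration $B=B_y$, we get equivalences
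$$C(\Lambda,y)\longrightarrow\operatorname{Cone}(B|_{\mathrm{Bl}}\to B)\longleftarrow\operatorname{Cone}(B|_{S\nu}\to B|_{L_\Lambda}).$$
The last space is the Thom space of $\nu$ over $B|_{L_\Lambda}$. A strict functor $\Lambda\to\Lambda'$ induces a map $L^{s'}\to L^s$ under which the preimage of $L_\Lambda$ is $L_{\Lambda'}$, and which is injective on the fibers of the normal bundles. The same is true of the map induced by an inclusion of Euclidean spaces. Such maps lift uniquely to the blowups, so the zigzag is natural.

Contracting paths to their starting points and using the homotopy lifting property, we find a map $\pi\colon N^{[0,1]}\to\PP$ over $N\times N$ whose restriction to constant paths is homotopic to the unit. It is a weak equivalence, hence a weak equivalence on each fiber. For $(\gamma_a)\in B|_{L_\Lambda}$, let $\pi_a$ be the value of $\pi$ on the $N$-component of $\gamma_a$. A normal vector is a tuple $(v_a)$ of tangent vectors at the endpoints, modulo tuples that are constant on blocks. For $a,b$ in the same block, put
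$$\rho(a\to b)=\pi_b^{-1}\pi_a,\qquad z(a\to b)=\pi_a^{-1}(v_b-v_a),$$
where $\PP$ acts trivially on $V$. This defines a natural map $B|_{L_\Lambda}\to\Omega^\Lambda_yN$, covered by a fiberwise isomorphism $\nu\to\xi\oplus(H\otimes V)$. The map is a weak equivalence. Indeed, fixing one path in each block does not change the weak homotopy type of the source, and after that the map is a product of fibers of $\pi$, up to homeomorphism.
\end{proof}

\subsection{Cubical models for $T_\lambda$}
Let $G$ be a set of two-element subsets of a finite set, that is, a simple graph. Let $\bar G$ be the partition into components. The excess of $\bar G$ will be called the excess of $G$. Put
$$c_G=[0,1]^G/\{\ell\mid\ell_e=0\text{ for some }e\},\qquad c_\emptyset=S^0.$$
For $G\subset G'$, include $c_G$ into $c_{G'}$ by setting the new coordinates equal to $1$. The \emph{support} of $\ell$ is $\{e\mid\ell_e<1\}$. Apart from the basepoint, $c_G$ has one cell for each possible support. Let $c^{(n)}_G$ be the subcomplex where the support has excess at most $n$. Then
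$$c_G^{(n)}/c_G^{(n-1)}=\bigvee_\lambda c^\lambda_G,$$
where $\lambda$ ranges over partitions of excess $n$, and $c_G^\lambda$ consists of the cells whose support generates $\lambda$.

Define $u\colon c^\lambda_G\to T_\lambda$ as follows. The barycentric coordinate of $u(\ell)$ at a partition $\mu$ is the length of the interval of those $t\in[0,1)$ for which $\{e\mid\ell_e\le t\}$ generates $\mu$. Let $E(\lambda)$ be the set of all pairs that lie in a block of $\lambda$. If the vertices are linearly ordered, call $G$ an \emph{increasing forest} if each vertex has at most one larger neighbor. Such a $G$ has no cycles, and $c_G^{\bar G}$ is the sphere $S^G$.

Both parts of the next lemma are classical. The second is Bj\"orner's basis \cite{Bj}.

\begin{lemma}\label{L:Cubical}
Let $\lambda$ have excess $n$. The following maps, given by $u$, are stable equivalences:
\begin{enumerate}
\item $c^\lambda_{E(\lambda)}\to T_\lambda$;
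\item $\bigvee_GS^G\to T_\lambda$, where $G$ ranges over increasing forests with $\bar G=\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear for $n=0$. Let $n>0$, and let $\calP'$ be $\calP(\lambda)$ without the discrete partition. The formula for $u$ defines a map of contractible spaces $c_{E(\lambda)}\to|\calP(\lambda)|/|\calP'|$. Filter the source by the excess of the support, and the target by the excess of the coarsest vertex of a simplex. On filtration quotients we obtain the wedge of the maps in (1) for all refinements of $\lambda$. By induction they are stable equivalences below the top filtration. Hence so is the top one.

(2) The $n$-dimensional complex $T_\lambda$ is equivalent to a wedge of $\prod_b(|b|-1)!$ spheres of dimension $n$, the product being over the blocks. This is also the number of our forests. The cycle $[S^G]$ is the signed sum of the maximal chains obtained by adding the edges of $G$ in some order. Let $m_G$ be the chain obtained by adding them in increasing order of their smaller endpoints.

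Suppose that $m_G$ occurs in $[S^{G'}]$, and that the edges added before $\{i,j\}\in G$, where $i<j$, are the same for $G$ and $G'$. At that stage, all elements other than $i$ and $j$ in the blocks of $i$ and $j$ are smaller than $i$, and have already been joined to their larger neighbor. So the only edge of $G'$ that can merge these two blocks is $\{i,j\}$. By induction $G'=G$. Thus the cocycles dual to the $m_G$ split the map on $\tilde H_n$. A split injection between free abelian groups of the same finite rank is an isomorphism.
\end{proof}

\section{The stable Taylor tower for a union of balls}\label{S:Balls}

Let $\Fin_*$ be the category of finite pointed sets. For $x=(U,K)\in\calO(M)\times\Fin_*$, put
$$F_x(V)=\map_*(K,F(U,V)).$$
In this section we describe the tower of $\Sigma^\infty_+F_x$ as a contravariant functor of $x$. All constructions are natural in $V$, which we often suppress.

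Let $S$ be the set of balls of $U$, and let $S_x=S\times(K\setminus*)$. We call the second coordinate the \emph{color}. Let $E_x$ be the set of two-element subsets of $S_x$ whose elements have the same color. A morphism $g\colon x\to x'$ induces a pointed map $(S_x)_+\to(S_{x'})_+$, in which a ball that lands in the collar goes to the basepoint. It also induces a pointed map $(E_x)_+\to(E_{x'})_+$. This sends $\{a,b\}$ to $\{ga,gb\}$ if these are distinct elements of $S_{x'}$, and to $*$ otherwise.

\subsection{The cube}
Let $J(U)\subset\Imm(U,N\times V)$ consist of the immersions that are injective on $U_*$ and on each $U_*\cup U_i$. Let $I_x$ be the singular complex of the space of $(K\setminus*)$-tuples of paths in $J(U)$ that start at $h|_U$. It is contractible. It is contravariant in $x$: we restrict immersions, and we use the constant path for a color that goes to the basepoint.

For $e=\{(i,k),(j,k)\}\in E_x$, let $O_e\subset I_x$ be the singular complex of the subspace where the $k$-th path ends at an immersion $f$ with $f(U_i)\cap f(U_j)=\emptyset$. The reason for the definition of $J(U)$ is the following property of $g\colon x\to x'$:
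\begin{equation}\label{E:Key}
g^*(O_{ge})\subset O_e\ \text{ if }ge\ne*,\qquad g^*(I_{x'})\subset O_e\ \text{ if }ge=*.
\end{equation}

Choose points $p_i\in U_i$, and let $y\in N^{S_x}$ send $(i,k)$ to $h(p_i)$. Let $B_e\subset B_y$ be the open set where the two endpoints indexed by $e$ are different. Evaluation at the $p_i$ gives a map $|I_x|\to B_y$ that takes $|O_e|$ into $B_e$.

\begin{lemma}\label{L:Shrink}
There is a natural equivalence $|\bigcap_{e\in E_x}O_e|\to F_x$. Evaluation is a weak equivalence from any union of intersections of the $O_e$ to the corresponding union of intersections of the $B_e$.
\end{lemma}

\begin{proof}
Let $G$ be a set of pairs of balls. Let $J_G\subset J(U)$ be defined by $f(U_i)\cap f(U_j)=\emptyset$ for $\{i,j\}\in G$. Let $\Imm_G\subset\Imm(U,N\times V)$ be defined by $f(p_i)\ne f(p_j)$ for the same pairs. Choose an isotopy of self-embeddings of $U$, fixing $\partial M$ and the $p_i$, that shrinks $U$ towards these. Precomposition preserves both spaces, and it eventually carries any compact subset of $\Imm_G$ into $J_G$. So $J_G\to\Imm_G$ is a weak equivalence.

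The case $G=\emptyset$ shows that $J(U)\simeq\Imm(U,N\times V)$, which gives the first assertion. Evaluation $\Imm(U,N\times V)\to L^S$ is a fibration. Hence the homotopy fiber of $J_G\to J(U)$ is equivalent to that of the inclusion into $L^S$ of the complement of the diagonals indexed by $G$. Taking products over the colors proves the second assertion for intersections. It follows for unions by Mayer--Vietoris, which holds for simplicial subsets and for open subsets.
\end{proof}

In particular, $F_x(V)$ is $(d+\dim V-2)$-connected, by general position in $L^S$.

For $G\subset E_x$, put $O_G=\bigcup_{e\in G}O_e$ and $Z_G=|I_x|/|O_G|$, with $Z_\emptyset=|I_x|_+$. Since $\bigcup_{e\in G}B_e=B_y^{\bar G}$, Lemmas~\ref{L:Shrink} and~\ref{L:Thom} show that $\Sigma^\infty Z_G$ is a homogeneous functor of $V$ whose degree is the excess of $G$. Define
$$Q(x)=\nat_{G\subset E_x}(c_G,\Sigma^\infty Z_G),\qquad Q_n(x)=\nat_{G\subset E_x}(c^{(n)}_G,\Sigma^\infty Z_G).$$
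The diagram $c$ is a finite cell complex, with one free cell of dimension $|G|$ at each $G$. So these strict constructions are homotopy invariant, and $Q(x)$ is the total homotopy fiber of the cube $\Sigma^\infty Z_G$.

Let $g\colon x\to x'$. If $*\notin gG$, define $g_*\colon c_G\to c_{gG}$ by taking the minimum of the coordinates in each fiber of $G\to gG$. For $\phi\in Q(x')$ put
$$(g^*\phi)_G=\begin{cases}g^*\circ\phi_{gG}\circ g_*&\text{if }*\notin gG,\\ *&\text{otherwise.}\end{cases}$$
The first part of \eqref{E:Key} provides the map $g^*\colon Z_{gG}\to Z_G$ used here. The second part shows that $I_{x'}$ goes to the basepoint of $Z_G$ when $*\in gG$, so $g^*\phi$ is natural in $G$. This makes $Q$ a functor of $x$. So is $Q_n$, because $g$ does not increase excess.

\begin{proposition}\label{P:Polynomials}
There are equivalences $\Sigma^\infty_+F_x\simeq Q(x)$ and $\TP_n\Sigma^\infty_+F_x\simeq Q_n(x)$, natural in $x$ and compatible as $n$ varies.
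\end{proposition}

\begin{proof}
The space $|\bigcap_eO_e|$ maps to the basepoint of $Z_G$ for every $G\neq\emptyset$. This gives a natural map $\Sigma^\infty_+|\bigcap_eO_e|\to Q(x)$. Filter $I_x$ by skeleta. A nondegenerate simplex $\sigma$ contributes a cube that is a sphere if $G\subset\{e\mid\sigma\notin O_e\}$ and a point otherwise. If $\sigma\notin O_e$ for some $e$, this cube is constant in the direction $e$, so its total fiber vanishes. The other simplices are those of $\bigcap_eO_e$. Total fibers of cubes of spectra commute with homotopy colimits, so the map is an equivalence.

The cells of $c$ exhibit $Q_n(x)$ as a finite extension of homogeneous functors of degree at most $n$. They exhibit the fiber of $Q(x)\to Q_n(x)$ as a finite extension of homogeneous functors of degree greater than $n$. The second assertion follows.
\end{proof}

Together with Lemma~\ref{L:Descent}, this describes the stable Taylor polynomials for every $N$.

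\begin{corollary}\label{C:Polynomials}
If $M$ is tame, then $\TP_n\Sigma^\infty_+F(M,-)\simeq\holim_{U\in\calO(M)}Q_n(U,S^0)$.
\end{corollary}

\subsection{The layers}
From now on, $\lambda$ ranges over partitions of $S_x$ of excess $n$ in which each block has a single color. Let $\lambda^\circ\in\calE_n$ be obtained by deleting the singletons. Put
$$O_\lambda=\bigcap_{\bar G=\lambda}O_G,\qquad \hat Z_\lambda=\operatorname{Cone}(|O_\lambda|\to|I_x|),\qquad R(x)=\prod_\lambda\map_*(T_\lambda,\Sigma^\infty\hat Z_\lambda).$$
By Lemma~\ref{L:Shrink}, the evaluation map $\hat Z_\lambda\to C(\lambda,y)$ is an equivalence, and so is $\hat Z_\lambda\to Z_G$ whenever $\bar G=\lambda$.

Say that $\lambda$ \emph{survives} $g\colon x\to x'$ if no element of $s(\lambda^\circ)$ goes to the basepoint, and the partition $g\lambda$ generated by the image of $\lambda^\circ$ has excess $n$. In that case $g$ carries spanning forests of $\lambda$ bijectively to spanning forests of $g\lambda$. So if $\bar G=\lambda$, then $*\notin gG$ and $gG$ generates $g\lambda$. By \eqref{E:Key} we obtain a map $\hat Z_{g\lambda}\to\hat Z_\lambda$. We also have $T_\lambda\to T_{g\lambda}$. These define the $\lambda$-component of a map $R(x')\to R(x)$. If $\lambda$ does not survive, we let that component be trivial. This makes $R$ a functor.

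\begin{lemma}\label{L:Layer}
There is an equivalence $R(x)\simeq\D_n\Sigma^\infty F_x$, natural in $x$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:Polynomials}, the layer is $\prod_\lambda\nat_G(c^\lambda_G,\Sigma^\infty Z_G)$. If $c^\lambda_G$ is not a point, then $O_\lambda\subset O_G$. So we can send $(\phi_\lambda)\in R(x)$ to the composites
$$c^\lambda_G\xrightarrow{\ u\ }T_\lambda\xrightarrow{\ \phi_\lambda\ }\Sigma^\infty\hat Z_\lambda\longrightarrow\Sigma^\infty Z_G.$$
It is enough to check naturality in $x$ on those $G$ with $\bar G=\lambda$. If $\lambda$ survives, it holds because $g_*$ commutes with $u$. If not, then $*\in gG$ or $gG$ has excess less than $n$, and both composites are trivial.

On the factor $\lambda$, our map is
$$\map_*(T_\lambda,\Sigma^\infty\hat Z_\lambda)\to\map_*(c^\lambda_{E(\lambda)},\Sigma^\infty\hat Z_\lambda)\to\nat_G(c^\lambda_G,\Sigma^\infty Z_G).$$
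The first arrow is an equivalence by Lemma~\ref{L:Cubical}(1). The second is an equivalence by induction over cells, since the cells are indexed by the $G$ with $\bar G=\lambda$.
\end{proof}

We now put this in the form needed for the main theorems. Let $\calC$ be $\calE_n^{\op}$, or $\calG_n$, or the full subcategory $\calF_n\subset\calG_n$ of hairy graphs that are forests. An object $c$ has a groupoid $\Pi_c$, and a morphism $c\to c'$ gives a strict functor $\Pi_{c'}\to\Pi_c$. This functor is surjective on objects, because every object of $\Pi_c$ is an endpoint of an arrow in any basis. Put
$$Y_x(c)=U^{s(\Pi_c)}\times K^{\pi_0\Pi_c}.$$
This is covariant in both $c$ and $x$.

\begin{definition}
A point $(\alpha,\kappa)\in Y_x(c)$ is \emph{degenerate} if $\alpha$ takes a value in $U_*$ or $\kappa$ takes the value $*$. Otherwise it determines a map $s(\Pi_c)\to S_x$, and the images of the arrows of $\Pi_c$ generate a partition of $S_x$. The point is \emph{good} if it is nondegenerate and this partition has excess $n$. All other points are \emph{bad}.
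\end{definition}

The degenerate and the bad points form subfunctors $Y^\dg_x\subset Y^\bad_x\subset Y_x$ in both variables, and they are unions of components. For fixed $x$, a morphism of $\calC$ also preserves nondegenerate points and their partitions. Consequently $\tnat_\calC((Y_x,Y^\bad_x);\Psi)$ is just the homotopy limit of $\Psi$ over the good part of $\calC\ltimes Y_x$. Likewise, using $Y_x^\dg$ gives the homotopy limit over the nondegenerate part. At a good point, a basis of $\Pi_c$ maps bijectively to a forest. So $\Pi_c$ is then a partition, and it maps strictly to the associated partition of $S_x$.

\begin{proposition}\label{P:PartitionBalls}
There is an equivalence, natural in $x$ and $V$,
$$\D_n\Sigma^\infty F_x(V)\simeq A_\calE(x):=\tnat_{\calE_n^{\op}}\big((Y_x,Y^\bad_x);\map_*(T_\Lambda,\Theta_V)\big).$$
\end{proposition}

\begin{proof}
By Lemma~\ref{L:Thom}, we may replace $\Theta_V$ with $\Sigma^\infty C(\Lambda,h\alpha)$. Let $(\alpha,\kappa)\in Y_x(\Lambda)$ be good, with partition $\lambda$. For each $a\in s(\Lambda)$, evaluate the path of color $\kappa(a)$ at the point $\alpha(a)$. This gives a map $|I_x|\to B_{h\alpha}$, continuous in $\alpha$. Let $G\subset E_x$ be the image of $E(\Lambda)$. The map takes $O_G$ into $B^\Lambda_{h\alpha}$, and $O_\lambda\subset O_G$. So it induces $\hat Z_\lambda\to C(\Lambda,h\alpha)$.

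Send $(\phi_\lambda)\in R(x)$ to the section that is trivial at bad points, and whose value at a good point is
$$T_\Lambda\longrightarrow T_\lambda\xrightarrow{\ \phi_\lambda\ }\Sigma^\infty\hat Z_\lambda\longrightarrow\Sigma^\infty C(\Lambda,h\alpha).$$
This is strictly natural in $\Lambda$. It is natural in $x$ because a good point remains good under $g$ exactly when its partition survives $g$. We get a natural map $R(x)\to A_\calE(x)$.

Since balls are contractible, the good part of $\calE_n^{\op}\ltimes Y_x$ is equivalent to $\coprod_\lambda(\calE_n\downarrow\lambda^\circ)^{\op}$. Each of these categories has the initial object $\lambda^\circ$. So
\begin{equation}\label{E:Product}
A_\calE(x)\simeq\prod_\lambda\map_*\big(T_\lambda,\Theta_V(\lambda^\circ,y)\big),
\end{equation}
and our map is induced by the stable equivalences $\hat Z_\lambda\to C(\lambda,y)\to C(\lambda^\circ,y)$. Now apply Lemma~\ref{L:Layer}.
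\end{proof}

\section{From partitions to graphs}\label{S:Graphs}

Our goal in this section is to identify $A_\calE(x)$ with
$$A(x):=\tnat_{\calG_n}\big((Y_x,Y^\dg_x);\map_*(W_\Gamma,\Theta_V)\big).$$

The nondegenerate part of $\calG_n\ltimes Y_x$ is equivalent to an ordinary category $\calX$. An object of $\calX$ is a hairy graph of rank $n$ with a map from its legs to $S_x$, using a single color on each component. We glue each leg to its image, and view the object as a graph $X$ whose vertices are the internal ones together with the \emph{external} vertices $S_x$. Morphisms collapse forests in which each tree contains at most one external vertex.

We will use the cell structure of the functor $W$. A point of $W_{X'}$ other than the basepoint has a \emph{type}, namely the isomorphism class of the graph obtained by collapsing the edges of length $0$. A set of types that is closed under collapses defines a subfunctor, and the points of type $X$ contribute the subquotient
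\begin{equation}\label{E:Cell}
\big(\calX(-,X)_+\wedge S^{E(X)}\big)/\Aut(X).
\end{equation}
The group acts freely on $\calX(-,X)$, so these are also homotopy orbits. The same description applies over $\calG_n$.

Order $S_x$ as $\{1,\dots,k\}$. An increasing forest $G\subset E_x$ with $n$ edges is an object of $\calX$, and $W_G=S^G$. The pairing of graphs in the next proof is the one used to compute the cohomology of Kontsevich's graph complex \cite{LV}. It preserves automorphism groups, which lets us apply it with coefficients in spectra.

\begin{lemma}\label{L:Cancel}
Evaluation at the increasing forests $G\subset E_x$ with $n$ edges is an equivalence
$$A(x)\longrightarrow\prod_G\map_*\big(S^G,\Theta_V(G)\big).$$
\end{lemma}

\begin{proof}
Put $\Phi(w)=\holim_\calX\map_*(w,\Theta_V)$, so that $A(x)=\Phi(W)$. Call every $X$ \emph{$0$-reducible}, and put $X_0=X$. Call $X$ \emph{$i$-reducible} if it is $(i-1)$-reducible and, in $X_{i-1}$, the vertex $i$ is either isolated, or univalent and adjacent to an external vertex. In that case, obtain $X_i$ from $X_{i-1}$ by deleting $i$ and its edge, if any. An edge between external vertices is never collapsed. Hence collapses of $X$ are the same as collapses of $X_i$, and the $i$-reducible types are closed under collapses. They define subfunctors $W=W^0\supset W^1\supset\dots\supset W^k$.

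We claim that $\Phi(W^{i-1}/W^i)\simeq*$. Suppose that $X$ is $(i-1)$-reducible but not $i$-reducible. Then in $X_{i-1}$ the vertex $i$ is either
\begin{enumerate}
\item[(a)] of valence at least two, or
\item[(b)] univalent, with its edge $e$ leading to an internal vertex.
\end{enumerate}
The operation $X\mapsto X/e$ is an equivalence from the groupoid of graphs of kind (b) to the groupoid of graphs of kind (a). Its inverse moves all the half-edges of $X_{i-1}$ at $i$ to a new internal vertex, and joins that vertex to $i$.

Give both $X$ and $X/e$ the \emph{height} $|E(X/e)|$. A collapse of an edge in a graph of kind (a) yields a graph that is $i$-reducible or has smaller height. The same is true for a graph of kind (b) and an edge other than $e$, because $i$ stays univalent. So height defines a finite filtration of $W^{i-1}/W^i$. Its quotients are wedges with one summand for each pair $(X,X/e)$. In this summand the cell of $X$ is attached to the cell of $X/e$ along the face $\ell_e=0$, and to the basepoint along all other faces. The summand is therefore the mapping cone of
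$$\big(\calX(-,X)_+\wedge S^{E(X/e)}\big)_{h\Aut(X)}\longrightarrow\big(\calX(-,X/e)_+\wedge S^{E(X/e)}\big)_{h\Aut(X)}.$$
Since $\Theta_V(X)\to\Theta_V(X/e)$ is an equivalence, Lemma~\ref{L:Representable} shows that $\Phi$ takes this map to an equivalence. This proves the claim.

It follows that $\Phi(W)\simeq\Phi(W^k)$. Every component of a graph contains an external vertex, so the $k$-reducible graphs are exactly the increasing forests. They have no nontrivial automorphisms or collapses. Thus $W^k=\bigvee_G\calX(-,G)_+\wedge S^G$, and we conclude by Lemma~\ref{L:Representable}.
\end{proof}

The ordering of $S_x$ is not natural in $x$. We only use it to check that a natural map is an equivalence.

\begin{proposition}\label{P:GraphBalls}
There is an equivalence of spectra with an action of $\OO(n)$, natural in $x$,
$$\partial_n\Sigma^\infty F_x\simeq\tnat_{\calG_n}\big((Y_x,Y^\dg_x);\map_*(W_\Gamma,\theta)\big).$$
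\end{proposition}

\begin{proof}
The assignment $\Gamma\mapsto\Pi_\Gamma$ is a functor $\calF_n\to\calE_n^{\op}$. For $\Gamma\in\calF_n$, define $v\colon W_\Gamma\to T_{\Pi_\Gamma}$ as follows. The coordinate of $v(\ell)$ at $\mu$ is the length of the interval of those $t\in[0,1)$ for which the edges of length at most $t$ connect the legs according to $\mu$. Every edge of $\Gamma$ separates two legs, so if some edge has length $1$, the coordinate at $\Pi_\Gamma$ vanishes. If the edges of length $0$ join two legs, the coordinate at the discrete partition vanishes. So $v$ is well defined. It is natural for collapses, because collapsed edges have length $0$.

Let $A_\calF(x)$ and $A_\calG(x)$ denote $\tnat((Y_x,Y_x^\bad);\map_*(W_\Gamma,\Theta_V))$, taken over $\calF_n$ and $\calG_n$ respectively. We have maps, natural in $x$ and $V$,
$$A_\calE(x)\xrightarrow{\ v^*\ }A_\calF(x)\longleftarrow A_\calG(x)\longrightarrow A(x).$$
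The middle one is an equivalence, because only forests have good points. Consider the resulting map $A_\calE(x)\to A(x)$. For an increasing forest $G$ with $\bar G=\lambda$, the map $S^G=W_G\to T_\lambda$ induced by $v$ is $u$. So under \eqref{E:Product} and Lemma~\ref{L:Cancel}, our map becomes the product over $\lambda$ of the maps
$$\map_*\big(T_\lambda,\Theta_V(\lambda^\circ,y)\big)\longrightarrow\prod_{\bar G=\lambda}\map_*\big(S^G,\Theta_V(G)\big)$$
induced by $u$ and by the equivalences $\Theta_V(\lambda^\circ,y)\to\Theta_V(G)$. These are equivalences by Lemma~\ref{L:Cubical}(2). By Proposition~\ref{P:PartitionBalls}, $\D_n\Sigma^\infty F_x\simeq A(x)$. Now apply $\partial_n$ and use (O3).
\end{proof}

\section{Derivatives of the unstable functor}\label{S:Unstable}

It is expected in general that the stable and unstable derivatives of a functor are related by Koszul duality \cite{AC,MT}. We prove directly the instance that we need. The following construction and its vanishing property are modeled on Pirashvili's work in functor homology; see for example \cite{Pi}.

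Let $t(K)=\map_*(K,\Sigma^\infty S^0)$. For a functor $A$ from $\Fin_*^{\op}$ to spectra, let $\Prim A=\hnat(t,A)$ be the spectrum of homotopy natural transformations. The functor $\Prim$ preserves homotopy limits, and evaluation at $S^0$ gives a natural map $\Prim A\to A(S^0)$.

\begin{lemma}\label{L:Prim}
\begin{enumerate}
\item If $A(K)=\map_*(K,E)$ for a spectrum $E$, then $\Prim A\to E$ is an equivalence.
\item Suppose that $A(K)=B(K,K)$, where $B$ is a functor of two variables that vanishes when either variable is a point. Then $\Prim A\simeq*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The functor $A$ is the fiber of $\prod_{\Fin_*(S^0,K)}E\to\prod_{\Fin_*(*,K)}E$. By the Yoneda lemma, $\Prim A$ is the fiber of $\map(t(S^0),E)\to\map(t(*),E)$, which is $E$.

(2) The wedge is right adjoint to the diagonal of $\Fin_*^{\op}$. Hence $\Prim A\simeq\hnat(t(K_1\vee K_2),B(K_1,K_2))$. We have $t(K_1\vee K_2)\simeq t(K_1)\vee t(K_2)$. The first projection is right adjoint to $K\mapsto(K,*)$, so
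$$\hnat\big(t(K_1),B(K_1,K_2)\big)\simeq\hnat\big(t(K),B(K,*)\big)\simeq*.$$
The other summand is symmetric.
\end{proof}

Let $\Id_r$ be the $r$-th Goodwillie approximation to the identity functor of pointed spaces \cite{G2,G3}. Then $\Id_1=\Omega^\infty\Sigma^\infty$. For $r\geq 2$, the map $\Id_rY\to\Id_{r-1}Y$ is a principal fibration with fiber $\Omega^\infty\big((\mathbb L_r\wedge Y^{\wedge r})_{h\Sigma_r}\big)$, where $\mathbb L_r$ is a spectrum with an action of $\Sigma_r$. If $Y$ is $k$-connected and $k\ge1$, then $Y\to\Id_rY$ is $((r+1)k+1)$-connected. In particular, $F_x\to\Id_rF_x$ has order $r+1$.

\begin{lemma}\label{L:Hurewicz}
For $U\in\calO(M)$, the Hurewicz map $\partial_nF_{(U,K)}\to\partial_n\Sigma^\infty F_{(U,K)}$, regarded as a map of functors of $K$, induces an equivalence on $\Prim$.
\end{lemma}

\begin{proof}
By (O2), we may replace $F_{(U,K)}$ with $\Id_nF_{(U,K)}$ in the source. By (O1), the fiber of the Hurewicz map then has a finite natural filtration with quotients $B_r(K,\dots,K)_{h\Sigma_r}$ for $2\le r\le n$, where
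$$B_r(K_1,\dots,K_r)=\partial_n\big(\mathbb L_r\wedge F_{(U,K_1)}\wedge\dots\wedge F_{(U,K_r)}\big).$$
By Lemma~\ref{L:Prim}(2), $\Prim$ vanishes on $B_r(K,\dots,K)$, and hence on its homotopy fixed points. It remains to show that, for each $K$, the norm map from homotopy orbits to homotopy fixed points is an equivalence.

By Proposition~\ref{P:Polynomials}, the functor $X=\Sigma^\infty F_{(U,K)}$ has a finite filtration with quotients $\D_aX$, $a\ge1$. So $X^{\wedge r}$ has a finite $\Sigma_r$-equivariant filtration with quotients
$$\bigvee_{a_1+\dots+a_r=j}\D_{a_1}X\wedge\dots\wedge\D_{a_r}X.$$
The $j$-th quotient is homogeneous of degree $j$. Therefore
$$B_r(K,\dots,K)\simeq\mathbb L_r\wedge\bigvee_{a_1+\dots+a_r=n}\big(\OO(n)_+\wedge\partial_{a_1}X\wedge\dots\wedge\partial_{a_r}X\big)_{h(\OO(a_1)\times\dots\times\OO(a_r))}.$$
This is the homotopy colimit of a $\Sigma_r$-equivariant bundle of spectra over the space of ordered orthogonal decompositions of $\R^n$ into $r$ nonzero subspaces. That space is a finite disjoint union of closed manifolds, and $\Sigma_r$ acts freely on it. Hence $B_r(K,\dots,K)$ is a finite extension of spectra induced from the trivial subgroup. For such spectra the norm map is an equivalence.
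\end{proof}

\begin{proposition}\label{P:UnstableBalls}
There are equivalences $\partial_nF(U)\simeq\bC_n(U)$ and $\partial_n\Sigma^\infty F(U)\simeq\bG_n(U)$, equivariant and natural in $U\in\calO(M)$, under which the Hurewicz map is the canonical map.
\end{proposition}

\begin{proof}
Write $\bG(K)$ for the right side of Proposition~\ref{P:GraphBalls}. Since $U_*$ deformation retracts to $\partial M$, formula \eqref{E:Twisted} gives
$$\bG(K)\simeq\holim_{\Gamma\to\Gamma'}\map_*\Big(K^{\wedge\pi_0\Gamma},\Sect\big((U^\Gamma,\partial(U^\Gamma));\map_*(W_{\Gamma'},\theta)\big)\Big).$$
In particular, $\bG(S^0)\simeq\bG_n(U)$. Let $Y_x^\dis(\Gamma)$ be $Y_x^\dg(\Gamma)$ if $\Gamma$ is connected, and $Y_x(\Gamma)$ otherwise. Replacing $Y^\dg_x$ with $Y_x^\dis$ replaces the terms with disconnected $\Gamma$ by a point, and so gives $\map_*(K,\bC_n(U))$. The cofiber of $\map_*(K,\bC_n(U))\to\bG(K)$ is thus a homotopy limit of functors $\map_*(K^{\wedge r},E)$ with $r\ge2$. By Lemma~\ref{L:Prim}(2), $\Prim$ vanishes on it.

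Since $\partial_n$ preserves finite products, $\partial_nF_{(U,K)}\simeq\map_*(K,\partial_nF(U))$. We now have maps
$$\map_*(K,\partial_nF(U))\longrightarrow\bG(K)\longleftarrow\map_*(K,\bC_n(U)).$$
Both induce equivalences on $\Prim$, the first by Lemma~\ref{L:Hurewicz}. By Lemma~\ref{L:Prim}(1), we get $\partial_nF(U)\simeq\Prim\bG\simeq\bC_n(U)$, compatibly with the maps to $\bG(S^0)$.
\end{proof}

\section{Proof of the main theorems}\label{S:End}

\begin{proof}[Proof of Theorem~\ref{T:Stable}, and of Theorem~\ref{T:Unstable} for tame $M$]
By Lemmas \ref{L:Descent} and~\ref{L:Cosheaf}, it is enough to give the equivalences naturally for $U\in\calO(M)$. For the two graph formulas, this is Proposition~\ref{P:UnstableBalls}.

For Theorem~\ref{T:Stable}(1), take $K=S^0$ in Proposition~\ref{P:PartitionBalls}. By excision we may discard the components where $\kappa$ takes the value $*$, which leaves $U^\Lambda$. It remains to see that the inclusion
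$$\Delta^\Lambda U\cup\partial(U^\Lambda)\subset Y_x^\bad(\Lambda)\cap U^\Lambda$$
is an equivalence. Choose a deformation retraction of $U$ onto $U_0=\partial M\sqcup\{p_i\}_{i\in S}$. It preserves both subspaces, and they have the same intersection with $U_0^\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Filtration}]
Filter $W$ by the cells \eqref{E:Cell} over $\calG_n$, in order of the number of edges. By Lemma~\ref{L:Representable}, $\bC_n(M)$ has a finite filtration with quotients
$$\map_*\Big(S^{E(\Gamma)},\Sect\big((M^\Gamma,\delta M^\Gamma);\theta\big)\Big)^{h\Aut(\Gamma)}.$$
These vanish unless $\Gamma$ is connected.

The group $\Aut(\Gamma)$ acts faithfully on $H=H^1(\hat\Gamma;\R)$. Indeed, if an automorphism acts trivially, its fixed set has Euler characteristic $1-n$ by the Lefschetz formula. So the fixed set is connected and carries all the cycles. It also contains the basepoint. Since $\hat\Gamma$ has no univalent vertex other than possibly the basepoint, the fixed set is everything.

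Hence $\iso(\R^n,H)$ is equivariantly equivalent to a closed manifold with a free action of $\Aut(\Gamma)$. Being finite, this smash factor of $\theta$ can be moved outside the section spectrum. Being free, it lets us replace homotopy fixed points with homotopy orbits. Now smash with $S^{nV}$, take homotopy orbits for $\OO(n)$, and interchange the two orbit constructions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Convergence}]
We first show that the tower converges. Let $X=F(U,-)$ with $U\in\calO(M)$. Its values are simply connected, because $d\ge4$. The spectra $(\mathbb L_r\wedge X^{\wedge r})_{h\Sigma_r}$ are polynomial functors of $V$, by the filtration in the proof of Lemma~\ref{L:Hurewicz}. By induction, each $\Id_rX$ is polynomial. Also $\TP_nX\simeq\TP_n\Id_rX$ for $r\ge n$. Therefore
$$\holim_n\TP_nX\simeq\holim_r\holim_n\TP_n\Id_rX\simeq\holim_r\Id_rX\simeq X.$$
By Lemma~\ref{L:Descent}, $\holim_n\TP_nF(M,\R^0)\simeq\holim_{U\in\calO(M)}F(U,\R^0)$. When $p\le d-3$, the space $\Emb(M,N)$ is the homotopy limit of the $\Emb(U,N)$, by the theorem of Goodwillie, Klein and Weiss \cite{GK,GKW,GW}. The same holds for immersions, by the Smale--Hirsch theorem. So the limit of the tower is $\Ebar(M,N)$.

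Next we estimate the layers. Let $\Gamma$ be a connected hairy graph of rank $j$, with $e$ edges and $l$ legs. It has $e-j$ internal vertices, so $2e\ge3(e-j)+l$, that is, $e\le3j-l$. Since $\Gamma$ is connected, $l\le j+1$. The spectrum $\Theta$ has no homotopy below degree $jd$, and the pair $(M^\Gamma,\partial(M^\Gamma))$ has homotopy dimension at most $pl$. So the quotient indexed by $\Gamma$ in Proposition~\ref{P:Filtration} has no homotopy below degree
$$jd-e-pl\ \ge\ jd-3j-(p-1)(j+1)\ =\ j(d-p-2)-p+1.$$
By the tame case of Theorem~\ref{T:Unstable} and (O4), the map $\TP_jF(M,\R^0)\to\TP_{j-1}F(M,\R^0)$ is $(j(d-p-2)-p+1)$-connected. These numbers increase to infinity with $j$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Unstable} in general]
Write $M$ as an increasing union of interiors $M_i$ of compact submanifolds that are neighborhoods of $\partial M$. Then $F(M,V)\simeq\holim_iF(M_i,V)$ \cite[Section 1]{W99}. Apply Theorem~\ref{T:Convergence} to $M_i$ and $N\times V$, with $p=\max(\dim M,1)$. It shows that $F(M_i,-)\to\TP_nF(M_i,-)$ has order $n+1$, with constants independent of $i$. A sequential homotopy limit lowers connectivity by at most one. So $F(M,-)\to\holim_i\TP_nF(M_i,-)$ has order $n+1$. By (O2), (O3), the tame case and Lemma~\ref{L:Cosheaf},
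\[\partial_nF(M)\simeq\holim_i\partial_nF(M_i)\simeq\holim_i\bC_n(M_i)\simeq\bC_n(M).\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Invariance}]
Multiplying the targets by a Euclidean space $V_0$ smashes the $n$-th derivatives with the invertible object $S^{nV_0}$. So we may assume that $g^*TN'\cong TN$. The pullback along $g\times g$ of a path groupoid for $N'$ is then a path groupoid for $N$. With this choice, the bundle $\theta$ for $N$ is pulled back from the one for $N'$. A homotopy $gh\simeq h'f$ identifies the two resulting coefficient systems on $\calG_n\ltimes M^\Gamma$. The map $f$ induces equivalences of the pairs that define $\bC_n$ and $\bG_n$. Apply \eqref{E:Twisted} and the two main theorems.
\end{proof}

We finish by showing that the stable theorem does need a finiteness assumption on $M$.

\begin{example}\label{Ex:Wild}
Let $M$ be a countably infinite discrete set, exhausted by finite subsets $M_i$, and let $N=\R^d$. We claim that $\partial_2\Sigma^\infty F(M)\to\holim_i\partial_2\Sigma^\infty F(M_i)$ is not an equivalence. By Lemma~\ref{L:Cosheaf}, there can then be no natural equivalences as in Theorem~\ref{T:Stable}.

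Since $\partial_2F$ commutes with this limit, it is enough to treat the cofiber of the Hurewicz map. We have $\mathbb L_2=S^{-1}$, and $F\to\TP_1F$ has order $2$ by the proof of Theorem~\ref{T:Unstable}. So the cofiber is $(\OO(2)_+\wedge\partial_1F\wedge\partial_1F)_{hG}$, where $G=\OO(1)\wr\Sigma_2$. The bottom homotopy group $A=\pi_{d-1}\partial_1F(M)$ is a product of copies of $\Z$, with a generator $e_a$ for each ordered pair $a$ of distinct points. The bottom homotopy group of the cofiber is $(\Z[\pi_0\OO(2)]\otimes A\otimes A)_G$. The norm of any of its elements is a pair of matrices of finite rank.

Now choose mutually disjoint pairs $a_1,b_1,a_2,b_2,\dots$. The sum $\sum_j1\otimes e_{a_j}\otimes e_{b_j}$ is an element of the inverse limit of the corresponding groups for the $M_i$, and its norm has infinite rank. It lifts to the homotopy limit by the Milnor sequence, but it does not come from $M$.
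\end{example}

\end{document}
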